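\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rank}{\textsc{HighRank}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spread}{spread}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\poly}{poly}

\title{Fixpoints of Contractions in Polyhedral Norms\\ in Quasi-Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that an $\eps$-approximate fixpoint of a map $f\colon X\to X$ on a polytope $X$ can be computed in quasi-polynomial time whenever $f$ is nonexpansive with respect to a given polyhedral norm. If the unit ball has $2m$ facets and contains $X$, our deterministic algorithm takes $(m\log\frac1\eps)^{O(\log m)}$ steps, up to a factor polynomial in the input size. Polynomial-time algorithms were found recently for the $\ell_\infty$-norm on a cube and for $\ell_p$-norms with even $p$. For general polyhedral norms, and even for the $\ell_\infty$-norm on a general polytope, we know of no earlier subexponential bound.

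The algorithm also handles contractions of other metric spaces that embed isometrically into $\ell_\infty^m$, among them Hilbert's and Thompson's metrics on polyhedral cones.

Our main tool is a covering theorem. A player repeatedly names a point, and an adversary removes a single one of the pyramids with apex at that point. We prove that the player can force the removal of an exponentially large grid in quasi-polynomial time. This also yields a cutting-plane method whose running time depends only doubly logarithmically on the scale of the solution.
\end{abstract}

\section{Introduction}

A map $f\colon X\to X$ on a metric space is \emph{$\lambda$-contracting}, for some $\lambda<1$, if it multiplies every distance by at most $\lambda$. It is \emph{nonexpansive} if it increases no distance. By Banach's theorem~\cite{Banach}, a contraction of a non-empty complete space has exactly one fixpoint. We study the task of finding an \emph{$\eps$-approximate fixpoint}, that is, a point at distance at most $\eps$ from its image, when $f$ is accessible through queries.

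On a space of diameter one, iterating $f$ solves this task in about $\frac1{1-\lambda}\log\frac1\eps$ steps. In the main applications, however, $1-\lambda$ and $\eps$ are exponentially small. This is the case for the $\ell_\infty$-contractions that arise from simple stochastic games~\cite{Condon} and for the $\ell_1$-contractions that arise from ARRIVAL~\cite{Haslebacher}. One would like a running time polynomial in the dimension $d$, in $\log\frac1\eps$, and in $\log\frac1{1-\lambda}$. The ellipsoid method achieves this for the Euclidean norm~\cite{STW}. At the other extreme, the problem is $\mathsf{CLS}$-complete if the metric is given by an arbitrary circuit~\cite{DTZ}.

Chen, Li, and Yannakakis~\cite{CLY} proved that polynomially many \emph{queries} suffice for the $\ell_\infty$-norm. Haslebacher, Lill, Schnider, and Weber~\cite{HLSW} extended this to all $\ell_p$-norms by generalizing the centerpoint theorem. Both algorithms give no efficient way to compute their queries. The authors of~\cite{HLSW} asked for time-efficient algorithms, and for results on wider classes of norms and metrics.

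The first question has since been answered for particular norms. Daskalakis, Farina, and Zhang~\cite{DFZ} gave a polynomial-time algorithm for every fixed even $p$. For the $\ell_\infty$-norm on a cube, Soleymani and Farina~\cite{SF} obtained quasi-polynomial time, and a technique of OpenAI~\cite{OpenAI} gives polynomial time, as explained by Fearnley~\cite{Fearnley}. These algorithms rely on special features of their norms: a power of the norm is a polynomial of low degree, or the balls are products of intervals.

We address the two questions together for \emph{polyhedral norms}, whose unit ball is an arbitrary centrally symmetric polytope. These norms are dense among all norms, and in general they have neither feature.

\subsection{Results}

A polyhedral norm can be written as $\|x\|_A=\|Ax\|_\infty$ for a matrix $A$ with $m$ rows, one for each pair of opposite facets of the unit ball. Our main result (Theorem~\ref{thm:polyhedral}) is a deterministic algorithm for maps $f\colon X\to X$ that are nonexpansive in such a norm, where $X$ is any polytope inside the unit ball. It finds an $\eps$-approximate fixpoint in time
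\[
  \Bigl(m\log\tfrac1\eps\Bigr)^{O(\log m)}\cdot\poly(\text{input size}).
\]
The bound does not depend on a contraction factor. It is quasi-polynomial in $d$ and $\log\frac1\eps$ as long as $m$ is quasi-polynomial in $d$. Examples are the Lipschitz norms $\max_{0\le i<j\le d}|x_i-x_j|/w_{ij}$ (with $x_0=0$), the sum of the $k$ largest absolute values of the entries for polylogarithmic $k$, and the $\ell_\infty$-norm itself on an arbitrary polytope. If $f$ is not nonexpansive, the algorithm returns either an approximate fixpoint or two points whose distance $f$ increases (Corollary~\ref{cor:total}).

The linear structure is not essential. Theorem~\ref{thm:metric} gives a similar bound for contractions of any metric space with an isometric embedding into $\ell_\infty^m$, provided that a certain minimax problem, which does not involve $f$, can be solved. This covers Hilbert's and Thompson's metrics on polyhedral cones (Corollary~\ref{cor:hilbert}).

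All of this follows from a \emph{covering theorem} (Theorem~\ref{thm:cover}), which plays the role that the centerpoint theorem plays in~\cite{HLSW}. It has two further consequences for feasibility problems given by separation oracles (Section~\ref{sec:separation}).

\subsection{Proof Techniques}

List the rows of $A$ and their negatives as $a_1,\dots,a_n$, where $n=2m$. If $x^\star$ is the fixpoint of a contraction $f$, put $h_u=\langle a_u,x^\star\rangle$. We search for $h$ in the whole space $\R^n$, although $f$ is defined only on a part of a $d$-dimensional subspace. Given a guess $y\in\R^n$, we find by linear programming the point $x\in X$ that minimizes $\max_u(y_u-\langle a_u,x\rangle)$, and we query $f(x)$. The point $f(x)$ cannot do better in this minimization, and some index $u$ witnesses that. On the other hand, $f(x)$ is closer to $x^\star$ than $x$ is. A short calculation then shows that $u$ does \emph{not} maximize $h_u-y_u$.

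So a query excludes just one index, chosen by an adversary. Call the number of indices $v$ with $h_v-y_v>h_u-y_u$ the \emph{rank} of $u$ at $y$. A query yields an index of rank at least $1$. We show how to find an index of rank at least $2b$ by polynomially many calls to a procedure that finds indices of rank at least $b$. After $\log_2 n$ doublings we would obtain rank $n$, which is impossible. Hence some query must hit an approximate fixpoint before that.

To double the rank at $y$, we call the weaker procedure at points $y+r$ with $r\ge0$. Consider the $2b$ largest entries of $h-y$, and call the smallest of them the threshold. Since $r\ge0$, no other entry can come to exceed the threshold. If fewer than $b$ entries still exceed it, then the answer $u$ lies below it, and $u$ has rank at least $2b$ at $y$ provided that $r_u=0$. Otherwise, the answer lies below half of those $2b$ entries, so the maximum of a random sample of $O(\log n)$ of them almost certainly exceeds the answer. We keep multiplicative weights on all candidates for such a sample, including its values, and choose $r$ to balance them. Correct candidates gain weight in rounds of the second kind, so such rounds are rare. Each candidate has only $O(\log n)$ parameters, and the weights can be handled in quasi-polynomial time.

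\subsection{Discussion}

\paragraph{Comparison to the Algorithms for $\ell_\infty$ on a Cube.}
The map $x\mapsto Ax$ embeds our space isometrically into $\ell_\infty^m$, and $f$ has a nonexpansive extension to the larger space by McShane's formula~\cite{McShane}. This does not give a reduction to the known algorithms, because evaluating the formula requires minimizing a non-convex function built from $f$ over all of $X$. Nor can the algorithm of~\cite{OpenAI,Fearnley} be run inside the subspace. It queries coordinatewise medians, and these leave the subspace: the points $(2,-1,-1)$, $(-1,2,-1)$, and $(-1,-1,2)$ have coordinate sum zero, but their median does not. It also needs a sign for every coordinate at every query, whereas we learn about only one coordinate.

We nevertheless borrow important ideas from that algorithm, which we know through Fearnley's exposition. These are the weighted \emph{bettors} who guess only a few coordinates, the choice of a balanced query by convex minimization, and the use of recursion to make feedback more reliable. Fearnley notes that the last idea also appears in~\cite{SF}. What we add is the reduction to excluding a single index and a rank-doubling recursion that works with such sparse feedback and without medians.

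\paragraph{Comparison to Centerpoint Algorithms.}
The algorithms in~\cite{CLY,HLSW} balance the entire remaining search space, which is what makes them slow. We balance only hypotheses of logarithmic dimension. The price is a quasi-polynomial number of queries.

\paragraph{Limits of the Result.}
We do not obtain polynomial time, and for the $\ell_\infty$-norm on a cube our bound is weaker than that of~\cite{OpenAI,Fearnley}. Because an answer concerns only one of $n$ indices, each of our $\log_2 n$ levels needs polynomially many rounds, where theirs needs constantly many. A polynomial-time version of the covering theorem would make all our results polynomial. Our bound is also of no use for norms that need exponentially many facets, such as the $\ell_1$-norm or the spectral norm.

\subsection{Further Related Work}

\paragraph{Contraction Maps.}
Earlier running times for $\ell_\infty$ and $\ell_1$ were obtained in~\cite{CLY2,FH}. Fan and Kim~\cite{FK} solve ARRIVAL in polynomial time. The method of~\cite{DFZ} works on general convex domains, and it applies whenever the gradient of a convex potential lies in a known linear space of small dimension and has coefficients of polynomial bit length.

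\paragraph{Quasi-Polynomial Recursions.}
Recursions of logarithmic depth that halve a size parameter have been used for parity games by Parys~\cite{Parys} and for Tarski fixpoints by Chen, Gao, Li, Rubinstein, and Yannakakis~\cite{CGLRY}. Our analysis of the weights is the standard one for multiplicative updates~\cite{LW}.

\subsection{Overview and Organization}

Section~\ref{sec:prelim} defines the problems. Section~\ref{sec:cover} proves the covering theorem, except for the computation of the balanced points, which is in Appendix~\ref{app:compute}. Section~\ref{sec:fixpoints} applies the theorem to fixpoints, and Section~\ref{sec:separation} applies it to separation oracles.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$. Throughout, $m\ge2$ and $\eps\in(0,\frac12]$. The numbers $\eps$ and $\lambda$ are rational and part of the input.

\begin{definition}[Contraction Map, Approximate Fixpoint]
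Let $(X,\dist)$ be a metric space and $0\le\lambda<1$. A map $f\colon X\to X$ is \emph{$\lambda$-contracting} on a subset $S\subseteq X$ if $\dist(f(x),f(x'))\le\lambda\dist(x,x')$ for all $x,x'\in S$. We omit $S$ if $S=X$. The map is \emph{nonexpansive} if the inequality holds on $X$ with $1$ in place of $\lambda$. A point $x$ is an \emph{$\eps$-approximate fixpoint} if $\dist(x,f(x))\le\eps$.
\end{definition}

None of our arguments needs distinct points to have positive distance, so pseudometrics are allowed too.

\begin{definition}[Polyhedral Norm]
A matrix $A\in\Q^{m\times d}$ of rank $d$ defines the \emph{polyhedral norm} $\|x\|_A=\|Ax\|_\infty$.
\end{definition}

Polytopes are non-empty, bounded, and given by rational linear inequalities. When $X$ is a polytope, we make the usual assumption that $f$ maps a rational point to a rational point whose encoding is at most polynomially longer. The next definition isolates what we need from a polyhedral norm.

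\begin{definition}[$\ell_\infty$-Presentation]\label{def:presentation}
An \emph{$\ell_\infty$-presentation of size $m$} of $(X,\dist)$ is a map $\varphi\colon X\to[-1,1]^m$ with $\dist(x,x')=\|\varphi(x)-\varphi(x')\|_\infty$, together with two oracles. Put $\psi=(\varphi,-\varphi)$ and $n=2m$.
\begin{itemize}
\item The \emph{evaluation oracle}, given $x\in X$ and $\delta>0$, returns $\psi(x)$ up to an error of $\delta$ in each coordinate.
\item The \emph{minimax oracle}, given $c\in\Q^n$ and $\delta>0$, returns a point $x\in X$ that minimizes $\max_{u\in[n]}(c_u-\psi_u(x))$ up to an additive error of $\delta$.
\end{itemize}
\end{definition}

Besides polynomial-time linear programming, we use the following consequence of the ellipsoid method.

\begin{fact}[{\cite[Section 4.3]{GLS}}]\label{fact:convex}
Let $\Phi\colon\R^n\to\R$ be convex and $C$-Lipschitz, and suppose that it can be evaluated at rational points. Given $C\ge1$, an integer $E\ge1$, and $\eta\in(0,1)$, one can find a rational $r\in[0,E]^n$ with $\Phi(r)<\min_{[0,E]^n}\Phi+\eta$ in oracle time polynomial in $n$ and $\log(CE/\eta)$.
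\end{fact}

\section{Covering with Pyramids}\label{sec:cover}

This section concerns only integer vectors. For $h\in\Z^n$, let $\spread(h)=\max_uh_u-\min_uh_u$.

\subsection{Pyramids and Ranks}

\begin{definition}[Pyramid]
For $y\in\Z^n$ and $u\in[n]$, the $u$-th \emph{pyramid} at $y$ is
\[
  P_u(y)=\{h\in\Z^n : h_u-y_u\ge h_v-y_v\text{ for all }v\in[n]\}.
\]
\end{definition}

These are the pyramids of~\cite{CLY}, written in signed coordinates. In each turn of the \emph{covering game}, the player names a point $y\in\Z^n$, the adversary answers with an index $u\in[n]$, and the pyramid $P_u(y)$ is removed.

\begin{theorem}[Covering Theorem]\label{thm:cover}
For all integers $n,M\ge2$, the player has a deterministic strategy that, against every adversary, removes every $h\in\Z^n$ with $\spread(h)\le M$. It names only points in $\{0,\dots,2nM\}^n$, and it takes $(n\log M)^{O(\log n)}$ turns and bit operations.
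\end{theorem}

We may assume that $n=2^D$ is a power of two. Otherwise, add fewer than $n$ coordinates, hide them from the adversary, and extend every $h$ by copies of $h_1$. This preserves the spread, and if the extended vector lies in a removed pyramid, then so does $h$.

\begin{definition}[Rank]
The \emph{rank} of $u\in[n]$ at $y$ with respect to $h$ is
\[
  \rank_h(u,y)=\bigl|\{v\in[n] : h_v-y_v>h_u-y_u\}\bigr|.
\]
\end{definition}

Note that $h\notin P_u(y)$ if and only if $\rank_h(u,y)\ge1$, and that no rank exceeds $n-1$. For the rest of this section, we fix
\[
  k=D+6,\qquad \rho=\frac1{16n},\qquad \kappa=\frac1{8n^2},\qquad
  \Lambda=k\bigl\lceil\log_2\bigl(n(nM+1)\bigr)\bigr\rceil,\qquad T=128n^2\Lambda,
\]
and $E_j=2^{D-j}M$ for $0\le j\le D$. We will use the identities
\begin{equation}\label{eq:params}
  2^{-k}=\frac\rho4,\qquad \rho\kappa n=\frac\kappa{16},\qquad \Lambda=\frac{T\kappa}{16}.
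\end{equation}

\subsection{Bettors and Balanced Raises}

Fix a positive integer $E\le nM$. A \emph{raise} is a vector $r\in\{0,\dots,E\}^n$.

\begin{definition}[Bettor]
A \emph{bettor} is a pair $\beta=(v,g)$ with $v\in[n]^k$ and $g\in\{0,\dots,E\}^k$. Its \emph{height} at $r$ is
\[
  H_\beta(r)=\max\{0,\ g_1-r_{v_1},\ \dots,\ g_k-r_{v_k}\}.
\]
The bettor is \emph{active} at $r$ if $H_\beta(r)>0$. It is \emph{hit} by $u\in[n]$ at $r$ if there is an $i\in[k]$ with $v_i=u$ and $g_i-r_u=H_\beta(r)$.
\end{definition}

Informally, the bettor believes that coordinate $v_i$ has to be raised by $g_i$. A bettor can be hit without being active. The number of bettors is $(n(E+1))^k\le e^\Lambda$.

\begin{definition}[Balanced Raise]
Let every bettor $\beta$ have a weight $w_\beta>0$, and let $W$ be the total weight. A raise is \emph{balanced} if, among all raises, it minimizes
\[
  \Phi(r)=\sum_\beta w_\beta H_\beta(r)+\kappa W\sum_{u\in[n]}r_u .
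\]
\end{definition}

At a balanced raise few bettors are active, but every coordinate that is raised at all is backed by some weight.

\begin{lemma}\label{lem:balanced}
Let $r$ be a balanced raise.
\begin{enumerate}
\item[(i)] The bettors that are active at $r$ have total weight at most $\kappa nW$.
\item[(ii)] If $r_u>0$, then the bettors that are hit by $u$ at $r$ have total weight at least $\kappa W$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), increase by one every coordinate of $r$ that is smaller than $E$. A term $g_i-r_{v_i}$ with $r_{v_i}=E$ is at most zero. Hence the height of every active bettor drops by one, and the other heights remain zero. The second term of $\Phi$ grows by at most $\kappa nW$, and $\Phi$ cannot decrease.

For (ii), decrease $r_u$ by one. Since all values are integers, the height of a bettor grows by one if it is hit by $u$ at $r$, and is unchanged otherwise. The second term of $\Phi$ drops by $\kappa W$, and again $\Phi$ cannot decrease.
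\end{proof}

\subsection{Doubling the Rank}

The procedure $\Rank(j,y)$ takes a level $j\in\{0,\dots,D\}$ and a point $y\in\Z^n$, and returns an index. For $j=0$, it names $y$ in the covering game and returns the adversary's answer. For $j\ge1$, it sets $E=E_j$, creates its own set of bettors, each of weight one, and performs $T$ rounds of the following steps.
\begin{enumerate}
\item Compute a balanced raise $r$.
\item Call $\Rank(j-1,y+r)$, and let $u$ be the result.
\item If $r_u=0$, give one vote to $u$.
\item Multiply by $\frac12$ the weight of every bettor that is hit by $u$ at $r$. Multiply by $1+\rho$ the weight of every other bettor that is active at $r$.
\end{enumerate}
It then returns an index with the largest number of votes.

\begin{lemma}\label{lem:doubling}
Let $h\in\Z^n$ satisfy $\spread(h-y)\le E_j$, and suppose that $h$ lies in none of the pyramids removed during a call $\Rank(j,y)$. Then the index returned by this call has rank at least $2^j$ at $y$ with respect to $h$.
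\end{lemma}
\begin{proof}
We use induction on $j$. The case $j=0$ is immediate. Let $j\ge1$ and $b=2^{j-1}$, so that $2b\le n$. Every raise $r$ satisfies $\spread(h-y-r)\le2E_j=E_{j-1}$. By induction, in every round the result $u$ has rank at least $b$ at $y+r$.

Let $B$ be a set of $2b$ indices with the largest values of $h-y$, where ties are broken arbitrarily. Let $t$ be the smallest of these $2b$ values, and put $e_v=h_v-y_v-t$ for all $v\in[n]$. Then
\[
  0\le e_v\le E_j\quad\text{for }v\in B,\qquad e_v\le0\quad\text{for }v\notin B.
\]
It suffices to show that the returned index $u^*$ has $e_{u^*}<0$, because then all of $B$ counts towards its rank.

Call a round with raise $r$ \emph{heavy} if at least $b$ indices $v$ satisfy $e_v-r_v>0$, and \emph{light} otherwise. Let $q$ be the number of heavy rounds, and let $p$ be the number of rounds in which no vote is given. Call a bettor $(v,g)$ \emph{truthful} if $v\in B^k$ and $g_i=e_{v_i}$ for all $i\in[k]$. There is exactly one truthful bettor for each $v\in B^k$. A truthful bettor $\beta$ can be hit by $u$ at $r$ only if $e_u-r_u=H_\beta(r)$.

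Consider first a light round with raise $r$ and result $u$. At least $b$ indices $v$ satisfy $e_v-r_v>e_u-r_u$, and one of them has $e_v-r_v\le0$. Therefore
\begin{equation}\label{eq:light}
  e_u-r_u<0\qquad\text{in every light round.}
\end{equation}
Heights are non-negative, so no truthful bettor is hit in a light round, and none of them loses weight.

Now consider a heavy round. Let $S$ be a set of $b$ indices with the largest values of $e-r$. These values are positive and $r\ge0$, so $S\subseteq B$. As $u$ has rank at least $b$ at $y+r$, we have $e_u-r_u<e_v-r_v$ for all $v\in S$. Hence a truthful bettor that holds an index from $S$ is active and is not hit, and its weight is multiplied by $1+\rho$. Since $|S|=|B|/2$, this applies to all truthful bettors except for a fraction $2^{-k}=\rho/4$. The weights of the exceptions are multiplied by at least $\frac12$. Thus the logarithm of the weight, averaged over the truthful bettors, grows by at least
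\[
  \Bigl(1-\frac\rho4\Bigr)\ln(1+\rho)-\frac\rho4\ln2\ \ge\ \frac\rho2,
\]
where we used $\rho\le\frac1{32}$ and $\ln(1+\rho)\ge\rho-\rho^2/2$. It follows that some truthful bettor ends with weight at least $e^{q\rho/2}$.

We compare this with the total weight. By Lemma~\ref{lem:balanced}(i), a round multiplies the total weight by at most $1+\rho\kappa n$. If no vote is given, then $r_u>0$, and Lemma~\ref{lem:balanced}(ii) improves this factor to $1+\rho\kappa n-\kappa/2$. The initial total weight is at most $e^\Lambda$. Taking logarithms and using~\eqref{eq:params}, we get
\[
  \frac{q\rho}2\ \le\ \Lambda+T\rho\kappa n-\frac{p\kappa}2\ =\ \frac{T\kappa}8-\frac{p\kappa}2 .
\]
Consequently $p\le T/4$ and $q\le T\kappa/(4\rho)=T/(2n)$.

At least $3T/4$ votes are given, so $u^*$ receives at least $3T/(4n)>q$ of them. One of its votes therefore comes from a light round. In that round the result was $u^*$ and $r_{u^*}=0$, so~\eqref{eq:light} gives $e_{u^*}<0$.
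\end{proof}

It remains to implement the first step of a round. We prove the following in Appendix~\ref{app:compute}.

\begin{lemma}\label{lem:compute}
In every round, a balanced raise can be computed from the earlier raises and results of the same call with $(n\log M)^{O(\log n)}$ bit operations. The weights need not be stored explicitly.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
The player runs $\Rank(D,0)$. Suppose that some $h$ with $\spread(h)\le M=E_D$ is not removed. By Lemma~\ref{lem:doubling}, the returned index has rank at least $2^D=n$, which is impossible.

The coordinates of the named points lie between $0$ and $E_1+\dots+E_D<nM$, which is at most $2nM$ in terms of the value of $n$ before padding. There are $T^D$ turns and at most $2T^D$ rounds in total. Since $T=O(n^2\log n\,\log(nM))$, the bound on the running time follows from Lemma~\ref{lem:compute}.
\end{proof}

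\section{Finding Fixpoints}\label{sec:fixpoints}

We first treat arbitrary $\ell_\infty$-presentations and then implement their oracles in concrete cases.

\subsection{Metric Spaces with an $\ell_\infty$-Presentation}

Fix a presentation $\varphi$ of size $m$, and recall that $n=2m$ and $\psi=(\varphi,-\varphi)$. Let $\delta$ be the largest power of two with $\delta\le(1-\lambda)\eps/16$, and put $M=2/\delta$.

Our algorithm runs the strategy of Theorem~\ref{thm:cover} and takes the part of the adversary. It answers a point $y$ as follows.
\begin{enumerate}
\item Call the minimax oracle with $c=\delta y$ and accuracy $\delta$ to get $x\in X$. Query $x'=f(x)$.
\item Evaluate $\psi(x)$ and $\psi(x')$ with accuracy $\delta$. Denote the results by $\tilde\psi(x)$ and $\tilde\psi(x')$.
\item If $\|\tilde\psi(x)-\tilde\psi(x')\|_\infty\le\eps-2\delta$, output $x$ and stop.
\item Otherwise, answer with an index $u$ that maximizes $\delta y_u-\tilde\psi_u(x')$.
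\end{enumerate}
Any output is an $\eps$-approximate fixpoint. For $z\in[-1,1]^m$, let $\hat z\in\Z^n$ be obtained by rounding down every coordinate of $(z,-z)/\delta$. Then $\spread(\hat z)\le M$. The next lemma says that the answers never remove the rounded fixpoint.

\begin{lemma}\label{lem:safe}
Consider a turn in which the algorithm answers $y$ with $u$. If $z\in[-1,1]^m$ satisfies $\|\varphi(x')-z\|_\infty\le\lambda\|\varphi(x)-z\|_\infty$, then $\hat z\notin P_u(y)$.
\end{lemma}
\begin{proof}
Put $h=(z,-z)$, and define for $w\in X$
\[
  Q(w)=\max_v\bigl(h_v-\psi_v(w)\bigr)=\|\varphi(w)-z\|_\infty,\qquad
  N(w)=\max_v\bigl(\delta y_v-\psi_v(w)\bigr).
\]
The algorithm did not stop, so $\eps/2\le\eps-4\delta<\dist(x,x')\le Q(x)+Q(x')\le2Q(x)$. Hence
\begin{equation}\label{eq:gap}
  Q(x)-Q(x')\ \ge\ (1-\lambda)Q(x)\ \ge\ (1-\lambda)\eps/4\ \ge\ 4\delta .
\end{equation}
By the choice of $u$ and the near-minimality of $x$, we have $\delta y_u-\psi_u(x')\ge N(x')-2\delta\ge N(x)-3\delta$. Together with~\eqref{eq:gap}, this gives
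\[
  h_u-\delta y_u=\bigl(h_u-\psi_u(x')\bigr)-\bigl(\delta y_u-\psi_u(x')\bigr)
  \le Q(x')-N(x)+3\delta\le Q(x)-N(x)-\delta .
\]
On the other hand, an index $v$ that attains the maximum in $Q(x)$ satisfies
\[
  h_v-\delta y_v=Q(x)-\bigl(\delta y_v-\psi_v(x)\bigr)\ge Q(x)-N(x).
\]
Thus $h_v/\delta-y_v\ge h_u/\delta-y_u+1$. Rounding down preserves this inequality, so $\hat z_v-y_v>\hat z_u-y_u$.
\end{proof}

If $f$ has a fixpoint $x^\star$, we could now take $z=\varphi(x^\star)$. To avoid this assumption and to handle violations later, we use McShane's extension~\cite{McShane}, as is done in~\cite{CLY}. We need it only in the analysis.

\begin{lemma}\label{lem:virtual}
If $f$ is $\lambda$-contracting on a non-empty finite set $S\subseteq X$, then there is a $z\in[-1,1]^m$ with $\|\varphi(f(x))-z\|_\infty\le\lambda\|\varphi(x)-z\|_\infty$ for all $x\in S$.
\end{lemma}
\begin{proof}
Define $F\colon[-1,1]^m\to[-1,1]^m$ by
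\[
  F_i(z)=\min\Bigl\{1,\ \min_{w\in S}\bigl(\varphi_i(f(w))+\lambda\|z-\varphi(w)\|_\infty\bigr)\Bigr\}.
\]
Every $F_i$ is $\lambda$-Lipschitz in the $\ell_\infty$-norm, so $F$ has a fixpoint $z$ by Banach's theorem. For $x,w\in S$, we have $\varphi_i(f(x))\le\varphi_i(f(w))+\lambda\|\varphi(x)-\varphi(w)\|_\infty$, with equality for $w=x$. Hence $F(\varphi(x))=\varphi(f(x))$ for all $x\in S$, and
\[
  \|\varphi(f(x))-z\|_\infty=\|F(\varphi(x))-F(z)\|_\infty\le\lambda\|\varphi(x)-z\|_\infty.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:metric}
Let $X$ have an $\ell_\infty$-presentation of size $m$, and let $f\colon X\to X$ be $\lambda$-contracting. An $\eps$-approximate fixpoint of $f$ can be found deterministically with
\[
  \Bigl(m\bigl(\log\tfrac1\eps+\log\tfrac1{1-\lambda}\bigr)\Bigr)^{O(\log m)}
\]
queries to $f$, oracle calls, and bit operations, once $\delta$ has been computed from the input. It suffices that $f$ is $\lambda$-contracting on the set of points that the algorithm queries.
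\end{theorem}
\begin{proof}
Suppose that the game ends without an output. Apply Lemma~\ref{lem:virtual} to the set of queried points to get $z$. By Lemma~\ref{lem:safe}, the vector $\hat z$ lies in none of the removed pyramids. This contradicts Theorem~\ref{thm:cover}, since $\spread(\hat z)\le M$. The bound follows from $\log M=O(\log\frac1\eps+\log\frac1{1-\lambda})$. The test in step 3 and the evaluations need only $O(\log M)$ bits of precision, as we may round $\eps$ down to a power of two beforehand.
\end{proof}

\subsection{Polyhedral Norms}

The assumption $\|x\|_A\le1$ in the next theorem is only a normalization, which can be achieved by scaling $A$ and $\eps$.

\begin{theorem}\label{thm:polyhedral}
Let $A\in\Q^{m\times d}$ have rank $d$, and let $X\subseteq\R^d$ be a polytope on which $\|x\|_A\le1$. Let $f\colon X\to X$ be nonexpansive with respect to $\|\cdot\|_A$. An $\eps$-approximate fixpoint of $f$ can be found deterministically with $(m\log\frac1\eps)^{O(\log m)}$ queries, and in time at most a polynomial in the input size times this bound. Every query is a rational point of polynomial encoding length.
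\end{theorem}
\begin{proof}
We use the presentation $\varphi(x)=Ax$. Its evaluation oracle is a matrix-vector product. Its minimax oracle is the linear program that minimizes $t$ subject to $x\in X$ and $c_u-\psi_u(x)\le t$ for all $u\in[n]$. The vectors $c=\delta y$ have $O(\log(m/\eps))$ bits per entry, so the program has an optimal solution of polynomial encoding length, which we can find in polynomial time.

Fix a vertex $x_0$ of $X$ and put $f'(x)=(1-\frac\eps4)f(x)+\frac\eps4x_0$. This map sends $X$ to itself and is $(1-\frac\eps4)$-contracting. Theorem~\ref{thm:metric} finds an $\frac\eps2$-approximate fixpoint $x$ of $f'$ within the claimed bounds. Finally,
\[
  \|x-f(x)\|_A\le\|x-f'(x)\|_A+\tfrac\eps4\|x_0-f(x)\|_A\le\eps.\qedhere
\]
\end{proof}

\subsection{Hilbert's and Thompson's Metrics}

Let $p_1,\dots,p_m$ be rational linear forms, and let $X$ be a polytope inside the open cone on which they are all positive. The two standard metrics of this cone~\cite{LN} are
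\[
  \dist_T(x,x')=\max_i\Bigl|\ln\frac{p_i(x)}{p_i(x')}\Bigr|,\qquad
  \dist_H(x,x')=\max_{i,j}\ \ln\frac{p_i(x)\,p_j(x')}{p_j(x)\,p_i(x')}.
\]

\begin{corollary}\label{cor:hilbert}
If $f\colon X\to X$ is $\lambda$-contracting with respect to $\dist_T$ or $\dist_H$, then an $\eps$-approximate fixpoint can be found in time $s^{O(\log m)}$, where $s$ is the total encoding length of $X$, the forms $p_i$, $\eps$, and $\lambda$.
\end{corollary}
\begin{proof}
The forms take their extreme values on $X$ at vertices. So we can compute an integer $R\le\poly(s)$ with $|\ln p_i|\le R/2$ on $X$ for all $i$. After dividing the metric and $\eps$ by $R$, we get a presentation with coordinates $\frac1R\ln p_i$ or $\frac1R\ln(p_i/p_j)$, respectively. These can be evaluated in polynomial time.

Every $\psi_u$ has the form $\frac1R\ln(p/q)$ with $p,q\in\{1,p_1,\dots,p_m\}$. Thus the condition $c_u-\psi_u(x)\le t$ is the linear inequality $p(x)\ge e^{R(c_u-t)}q(x)$. In our calls we have $0\le c_u\le4n$, and the optimal value of $t$ lies within $1$ of $\max_uc_u$, so all exponents are $O(nR)$ in absolute value. Round each exponential down to a rational number, losing at most a factor $e^{R\delta/2}$. The resulting system is feasible on $X$ whenever $t$ is at least the optimal value, and each of its solutions has value at most $t+\delta/2$. Bisection on $t$ down to width $\delta/2$ therefore implements the minimax oracle in polynomial time. Now apply Theorem~\ref{thm:metric}.
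\end{proof}

\subsection{Total Search Version}

The promise that $f$ is nonexpansive can be dropped, and a pair of points is enough to certify that it fails. In contrast, the total version of the $\ell_1$-problem in~\cite{HLSW} uses larger certificates, because its authors could not extend a partial contraction to the whole domain. We need no such extension, since Lemma~\ref{lem:virtual} works in the ambient cube.

\begin{corollary}\label{cor:total}
In the setting of Theorem~\ref{thm:polyhedral}, let $f\colon X\to X$ be arbitrary. Within the same bounds, one can find either an $\eps$-approximate fixpoint or two points $x,x'\in X$ with $\|f(x)-f(x')\|_A>\|x-x'\|_A$.
\end{corollary}
\begin{proof}
If the algorithm gives no output, then by Theorem~\ref{thm:metric} the map $f'$ is not $(1-\frac\eps4)$-contracting on the queried points. Hence $f$ increases the distance between two of them. Checking all pairs at most squares the running time.
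\end{proof}

\section{Separation Oracles}\label{sec:separation}

We record two other uses of the covering theorem. The first concerns tropical inequalities, whose feasibility problem is equivalent to mean-payoff games~\cite{AGG}. Here the system may be exponentially large, and we see only one violated inequality at a time.

\begin{corollary}
Consider a system of inequalities in $n$ variables, each of the form $z_u\le\max_{v\in V}(c_v+z_v)$ with its own $u$, $V$, and $c$. An oracle, given $y\in\Z^n$, either confirms that $y$ is a solution or returns the index $u$ of a violated inequality. If there is an integer solution of spread at most $M$, then some integer solution can be found in oracle time $(n\log M)^{O(\log n)}$.
\end{corollary}
\begin{proof}
Let the oracle be the adversary, and let $h$ be the promised solution. If $y$ violates an inequality, then some $v\in V$ satisfies both $h_u\le c_v+h_v$ and $y_u>c_v+y_v$. So $h\notin P_u(y)$. By Theorem~\ref{thm:cover}, the oracle must confirm some query.
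\end{proof}

The second concerns ordinary convex cones. The usual volume argument for the ellipsoid method gives a bound polynomial in $M$ for the following problem. Ours is polylogarithmic in $M$ for fixed $n$, and quasi-polynomial in $n$ and $\log M$.

\begin{corollary}
Let $K\subseteq\R^n$ be a convex cone. An oracle, given $Z$, either confirms $Z\in K$ or returns $c\ne0$ with $\langle c,Z\rangle\le0\le\langle c,Z'\rangle$ for all $Z'\in K$. Suppose that, for some $Z^\star\in[1,2^M]^n$, the cone contains every $Z$ with $|Z_u-Z^\star_u|\le\eps Z^\star_u$ for all $u$. Then a point of $K$ can be found with $(n\log M)^{O(\log n)}\poly(\log\frac1\eps)$ oracle calls, arithmetic operations, and comparisons on real numbers.
\end{corollary}
\begin{proof}
We may assume that $\eps$ is a power of two. Put $h_u=\lfloor\log_2Z^\star_u\rfloor$. By Theorem~\ref{thm:cover}, it suffices to find, for a given $y$, either a point of $K$ or an index $u$ with $h\notin P_u(y)$. Divide each coordinate $u$ by $2^{y_u}$, which we compute by repeated squaring. We may then assume that $y=0$, with $Z^\star$ an arbitrary positive vector.

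Run the ellipsoid method on $\Omega=[1,4n]^n$, stopping if the oracle confirms a point. Suppose that it returns $c$ for a point $Z\in\Omega$, scaled so that $\|c\|_\infty=1$. Round every entry $c_u-\eps|c_u|$ up to a multiple of $\eps/(8n^2)$, and call the result $c'$. Then $\langle c',Z^\star\rangle\ge0$ by the promise, while $\langle c',Z\rangle\le-\eps/2$. We cut through $Z$ with normal $c'$. If a point of $\Omega$ satisfies $\langle c',\cdot\rangle\ge0$ for all cuts, then no point within $\ell_\infty$-distance $\eps/(8n)$ of it is cut off. So after $O(n^2\log(n/\eps))$ steps, the volume bound shows that no such point exists.

The vectors $c'$ are rational with few bits. Linear programming thus yields a non-negative combination $a$ of them with $\langle a,Z\rangle<0$ for all $Z\in\Omega$. We also have $\langle a,Z^\star\rangle\ge0$. Let $a_u$ be the most negative entry of $a$, and let $a^+$ be the sum of its positive entries. Evaluating at the appropriate corner of $\Omega$ gives $4na^+<n|a_u|$. Hence
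\[
  |a_u|\,Z^\star_u\le a^+\max_vZ^\star_v<\tfrac14|a_u|\max_vZ^\star_v ,
\]
and so $h_u<\max_vh_v$, as required.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:compute}}\label{app:compute}

There are exponentially many bettors, so we treat them in classes of equal weight. We first show how to count a class, then how to evaluate $\Phi$, and finally how to minimize it.

\subsection{Counting Solutions of Difference Constraints}

A \emph{difference system} in integer variables $g_1,\dots,g_\ell$ consists of one inequality $g_i-g_{i'}\le c_{ii'}$ for each pair $i,i'\in\{0,\dots,\ell\}$. Here $g_0=0$, the $c_{ii'}$ are integers, and the inequalities are required to imply $0\le g_i\le E$.

\begin{lemma}\label{lem:count}
The solutions of a difference system can be counted in time $2^{O(\ell^2)}$ times a polynomial in $\log E$ and the encoding length of the system.
\end{lemma}
\begin{proof}
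For $s\ge0$ and $a\in\{0,\dots,2^s-1\}^\ell$, put $a_0=0$ and write $g=2^sg'+a$. The solutions $g$ of this form correspond to the integer solutions $g'$ of
\[
  g'_i-g'_{i'}\le\bigl\lfloor(c_{ii'}-a_i+a_{i'})/2^s\bigr\rfloor,\qquad g'_0=0.
\]
Call this a system of level $s$. Since $|a_i-a_{i'}|<2^s$, each right-hand side takes at most three values as $a$ varies. So there are at most $3^{(\ell+1)^2}$ distinct systems of each level. Splitting by the parities of $g'$ expresses the count for a system of level $s$ as a sum of $2^\ell$ counts for systems of level $s+1$. Once $2^s>E$, the only possible solution is $g'=0$. Recursion with memoization gives the bound.
\end{proof}

\subsection{Evaluating $\Phi$}

The formula for $\Phi$ makes sense for all $r\in\R^n$ and defines a convex function. Suppose first that $r$ is an integer vector. We handle the $n^k$ choices of $v\in[n]^k$ one by one.

Fix $v$. Call two vectors $g\in\{0,\dots,E\}^k$ \emph{equivalent} if, for $r'=r$ and for every earlier raise $r'$ of the current call, they induce the same order, including ties, on the $k+1$ numbers
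\[
  0,\quad g_1-r'_{v_1},\quad\dots,\quad g_k-r'_{v_k}.
\]
Equivalent bettors were active and hit in the same rounds, so they have the same weight, which is easy to compute. On each class, the height at $r$ is either identically zero or equal to $g_i-r_{v_i}$ for a fixed $i$.

The classes lie in distinct faces of an arrangement of $h_0\le T(k+1)^2$ hyperplanes in $\R^k$. Such an arrangement has at most $\sum_{i=0}^k2^i\binom{h_0}i\le(2h_0+1)^k$ faces. Each class is the solution set of a difference system, because a strict inequality between integers can be written as a non-strict one. We list the classes by inserting one hyperplane at a time. Each insertion splits a class into at most three parts, and we discard the empty parts using Lemma~\ref{lem:count}.

The same lemma gives the size of each class. It also gives the sum of $g_i$ over the class, since this sum is the number of solutions after adding a variable $g_{k+1}$ with $1\le g_{k+1}\le g_i$. From these numbers we obtain $W$ and $\Phi(r)$ exactly. As $k=O(\log n)$, the time is $n^k\,(2h_0+1)^k\,2^{O(k^2)}=(n\log M)^{O(\log n)}$ times a polynomial in $T$ and the encoding length of $r$.

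Now let $r$ be rational. For $\theta\in[0,1)$, let $r^\theta$ have the coordinates $\lfloor r_u+\theta\rfloor$. Rounding commutes with taking maxima, so $H_\beta(r^\theta)=\lceil H_\beta(r)-\theta\rceil$. For every real $a$, both $\lfloor a+\theta\rfloor$ and $\lceil a-\theta\rceil$ have average $a$ over $\theta\in[0,1)$. Therefore
\begin{equation}\label{eq:round}
  \Phi(r)=\int_0^1\Phi(r^\theta)\,d\theta .
\end{equation}
The vector $r^\theta$ takes at most $n+1$ values, so $n+1$ evaluations at integer vectors give $\Phi(r)$.

\subsection{Minimizing $\Phi$}

Every weight is a product of at most $T$ factors from $\{\frac12,1+\frac1{16n}\}$. Hence the values of $\Phi$ at integer vectors are integer multiples of $\eta=\kappa(16n)^{-T}$. Moreover, $\Phi$ is Lipschitz with constant at most $2W\le2^{T+1}e^\Lambda$. By Fact~\ref{fact:convex}, with $\poly(T)$ evaluations we find $r\in[0,E]^n$ with $\Phi(r)<\min_{[0,E]^n}\Phi+\eta$.

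All vectors $r^\theta$ are raises. By~\eqref{eq:round}, the best of them has value at most $\Phi(r)$, so it exceeds the minimum over all raises by less than $\eta$. It is therefore a balanced raise. This completes the proof of Lemma~\ref{lem:compute}.\qed

\end{document}
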